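\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs,fullpage,times}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\own}{\operatorname{own}}
\newcommand{\obs}{\operatorname{obs}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\BPL}{\mathsf{BPL}}
\newcommand{\one}{\mathbf 1}
\newcommand{\x}{\mathbf x}

\title{\bf Self-Stabilizing Finite-State Populations\\ Compute Exactly Randomized Logspace, Even Under Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $n$ anonymous agents which have a constant number of states and interact in random pairs. The rules do not depend on $n$, the initial configuration is arbitrary, and every transmitted bit is flipped with an unknown probability bounded away from $1/2$. Dudek and Kosowski showed that, without noise, such a population can broadcast a bit and detect a source.

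We determine everything that it can decide in polynomial time. A symmetric predicate of the inputs can be made known to all but an $\eps$-fraction of the agents if and only if it belongs to $\BPL$. This includes exact majority, parity, and primality of $n$. We also solve noisy broadcast in $(1+n/\Delta^2)\polylog n$ rounds, where $\Delta$ is the lead of the correct sources. This matches, up to polylogarithmic factors, a lower bound for agents with unlimited memory. Finally, we build a leaderless clock with period $\Theta(\log n)$. It yields an input-controlled clock of a kind that Dudek and Kosowski considered unlikely to exist.

The protocols never rely on a state being rare. They measure time by amplifying the fluctuations of the population, and they keep the tape of a Turing machine in the digits of its state frequencies.
\end{abstract}

\section{Introduction}

A population can hold information that none of its members is able to represent. Dudek and Kosowski~\cite{DK} turned this idea into protocols, in which the presence of a single source is encoded by an oscillation of the whole population. Their agents have a constant number of states, know nothing about $n$, and recover from every configuration. Under these three constraints they solved two tasks, broadcast and detection. We ask how much else is possible.

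There is reason to expect little. Finite-state populations are usually organized by something rare: a leader, a small junta, or a nearly extinct species. But a dense configuration produces every producible state in abundance within constant time~\cite{Doty}, and noise keeps triggering every rule at a constant rate. Dudek and Kosowski met this obstacle when sources are numerous, and doubted that even a clock of logarithmic period could overcome it~\cite[Section 5]{DK}.

We show that rarity is unnecessary. What we make small is the \emph{difference} between the frequencies of two abundant states. A symmetric rule can drive such a difference down to the size of the fluctuations, about $n^{-1/2}$, whatever the noise rate. This gives the population a time scale of $\log n$ and a precision of $\Theta(\log n)$ bits, and these suffice for general computation.

\subsection{Problems and Model}\label{model}

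Each of $n$ agents has a read-only input from a finite alphabet $\Sigma$ and a state from a finite set. We write $n_\sigma$ for the number of agents with input $\sigma$. The input and state determine a message of a constant number of bits, and the state determines an output.

In each \emph{step}, an ordered pair of distinct agents, the initiator and the receiver, is drawn uniformly. The receiver gets the initiator's message with each bit flipped independently with probability $\delta$. It then updates its state by a randomized rule with rational probabilities. The initiator does not change. A \emph{round} is $n$ steps. A protocol may depend on a bound $\delta_0<1/2$, and must work for all $\delta\in[0,\delta_0]$. It is \emph{universal}: it does not depend on $n$.

A protocol solves a problem \emph{with $\eps$-error in $T$ rounds} if, for all inputs, all initial states and every $t\ge Tn$, at least $(1-\eps)n$ agents give the correct output at step $t$, with probability $1-O(1/n)$. Since the initial states are arbitrary, such a protocol also recovers from any change of the inputs.

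\begin{description}
\itemsep0em
\item[Problem \textsc{Broadcast}.] The inputs are $+1$, $-1$ (sources) and $0$, with $\Delta=n_{+1}-n_{-1}\neq0$. Output the sign of $\Delta$.
\item[Problem \textsc{Decide}$(\Pi)$.] Here $\Pi$ is a fixed predicate on $\Sigma^*$ which is \emph{symmetric}, that is, depends only on the counts $n_\sigma$. Output the value of $\Pi$ on the inputs.
\end{description}

Some error is unavoidable when $\delta>0$. In a protocol for \textsc{Broadcast}, a non-source must be able to reach either output from any state, through a bounded sequence of messages. In any round it receives exactly that sequence with constant probability.

\subsection{Our Results}

Let $\BPL$ be the class of predicates decidable with bounded error in logarithmic space and polynomial time.

Our main result (Theorem~\ref{thm:bpl}) is that \textsc{Decide}$(\Pi)$ is solvable in polynomially many rounds exactly when $\Pi\in\BPL$. Even a noiseless finite-state population with a leader and a clean start can be simulated in $\BPL$. Thus arbitrary initialization, one-way communication and noise together cost no computational power.

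For \textsc{Broadcast} we obtain $(1+n/\Delta^2)\polylog n$ rounds (Theorem~\ref{thm:br}). Both results rest on a simulation of $O(\log n)$-space programs with polylogarithmic slowdown (Theorem~\ref{thm:sim}). That simulation is driven by a clock of period $\Theta(\log n)$ (Theorem~\ref{thm:clock}), which also answers the question left open in~\cite{DK} (Corollary~\ref{cor:dk}).

The theorems are stated in Section~\ref{designs} and proved in the sections after it. The numbers of states, and the exponent of the polynomial in Theorem~\ref{thm:bpl}, are very large. We have not tried to reduce them.

\begin{table}[h]
\small\centering
\begin{tabular}{p{2.7cm}p{6.8cm}p{4.9cm}}
\toprule
From any start & Earlier work & Here: $O(1)$ states, universal, noisy\\
\midrule
Predicates & detection and broadcast, no noise~\cite{DK} & all symmetric predicates in $\BPL$\\[1mm]
Noisy broadcast & $O(n\log n)$ rounds, $O(\log n)$ bits, $n$ known approximately~\cite{DKNV} & $(1+n/\Delta^2)\polylog n$ rounds\\[1mm]
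$\Theta(\log n)$ clock & $O(1)$ states and a small junta~\cite{DK,KU}; $O(\log\log n)$ states and an estimate of $n$~\cite{GGS} & no junta, no estimate of $n$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Comparison to the State-of-the-Art}

\paragraph{Other work on the problems.}
Angluin et al.~\cite{AADFP} simulated logarithmic-space machines by finite-state populations, with high probability. Their simulation needs a clean start and noiseless interactions, since it elects a leader and keeps exact token counts. If self-stabilization must be exact and permanent and $n$ is unknown, no nonconstant predicate defined on all inputs is computable~\cite{MO}. The model of~\cite{DK} lies between these two. To our knowledge its power was unknown, even without noise.

Boczkowski, Feinerman, Korman and Natale~\cite{BFKN} proved that broadcast from $\Delta$ agreeing sources needs $\Omega(n/\Delta^2)$ rounds whenever each message can be received as any other with constant probability. Their bound covers our model for fixed $\delta>0$, and allows unlimited memory and synchronized clocks. D'Archivio, Korman, Natale and Vacus~\cite{DKNV} achieve $O(n\log n)$ synchronous rounds from arbitrary initial states, with $O(\log n)$ bits per agent and a built-in estimate of $n$. They obtain the dependence on $\Delta$ under a simultaneous start. We need neither growing memory nor the estimate. On the other hand, they use two-bit messages, allow more general channels, and make every agent correct.

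G\k{a}sieniec, Grodzicki and Stachowiak~\cite{GGS}, improving on~\cite{BBHK}, give a recovering leaderless clock with $O(\log\log n)$ states, given a polynomial estimate of $n$. They prove this optimal if \emph{all} agents must show adjacent hours. Theorem~\ref{thm:clock} shows that the lower bound disappears once an $\eps$-fraction may disagree.

\paragraph{Originality of methods.}
Several ingredients are known. Our amplifier is the three-state majority dynamics of~\cite{AAE}. Stone and Holmes~\cite{SH} showed that weak noise gives an attracting heteroclinic cycle a period logarithmic in the noise, and our clock uses this effect. Lemma~\ref{lem:escape} is a variant of a standard escape estimate; see~\cite[Lemma 2.4]{GGS}. Storing a stack in a real number goes back to~\cite{Moore,SS}, and iterating a map by alternately updating two copies of a variable appears in~\cite{Bra}. That a system with noise $\nu$ can hold about $\log(1/\nu)$ bits is the subject of~\cite{BSR}.

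We add a clock that recovers from every configuration, and a memory that remains accurate to $n^{-\Omega(1)}$ under a constant, unknown noise rate. We also add a way of measuring $n$ and the input counts \emph{exactly}, far below the level of the fluctuations.

\subsection{Other Related Work}

Finite-state protocols that must be correct with certainty compute the semilinear predicates~\cite{AAER}. With high probability and a clean start, these can be computed in polylogarithmic time~\cite{KU}. Limiting frequencies were used to represent numbers in~\cite{BFK}. Self-stabilizing broadcast with short messages is studied in~\cite{BKN}, and detection under spurious transitions, with $O(\log n)$ states, in~\cite{ADKSU}.

\section{Preliminaries: Building Blocks for Noisy Populations}

\subsection{Fields and Drift}

We describe a protocol by rules with constant rates. Each agent fires each rule, as receiver, at the times of an independent Poisson process. This is the model of Section~\ref{model}, with the receiver choosing a rule in proportion to its rate. A unit of time is $\Theta(1)$ rounds, except with probability $e^{-\Omega(n)}$.

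Fix a constant $D\ge2$. All claims concern large $n$ and times in $[0,n^D]$. The term \emph{w.h.p.} means with probability $1-O(n^{-D})$, uniformly in the inputs, the initial states and $\delta$. Suppose the output is correct throughout $[T,n^D]$ w.h.p., where $T=o(n^D)$. By the Markov property, the problem is then solved in $O(T)$ rounds. The letters $c,C$ denote positive constants which may change from line to line.

A \emph{field} is a variable with values in $\{-1,0,1\}$ held by every agent. There are read-only fields $\one$, with value $1$, and $\one_\sigma$, the indicator of input $\sigma$. A field is transmitted as two signs whose average is its value, each repeated an odd number of times. The receiver picks one of the two at random and decodes it by majority. The resulting \emph{reading} $\obs(x)$ is a sign whose mean is $\lambda$ times the initiator's value of $x$. The unknown factor $\lambda\in[\lambda_0,1]$ is the same for all fields, and enough repetition brings $\lambda_0$ as close to $1$ as we wish. We fix $\lambda_0$ last.

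The receiver's own value is $\own(x)$. For $r\in[-1,1]$, the assignment $x\leftarrow r$ sets $x$ to a random sign with mean $r$. In formulas, $x(t)$ is the population mean of the field $x$, and $\x(t)$ is the vector of all means.

The population mean of any function of input and state is the sum of an integrated \emph{drift} and a martingale $M$. We compute drifts as if the two agents were drawn independently, which causes an error $O(1/n)$. The martingale has jumps $O(1/n)$ at rate $O(n)$. Put
\[
\nu=n^{-0.45}.
\]
By Freedman's inequality~\cite{Fre}, except with probability $e^{-n^{\Omega(1)}}$, all these martingales vary by $O(\nu)$ on every unit interval. We work on this event. Subtracting $\int_0^te^{r-t}\,dM(r)=O(\nu)$ from a mean $x$ leaves a Lipschitz function whose derivative $\dot x$ is the drift plus $O(\nu)$. So we may argue as with differential equations, up to errors $O(\nu)$.

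\subsection{Filters and Controls}

An \emph{observation} is the vector of readings obtained in one interaction. Let $f$ be a function of $h$ observations, affine in each, with values in $[-1,1]$. A \emph{filter} of rate $R$ is a field $y$ with one rule, of rate $R$: add the new observation to a private buffer of the last $h$, and set $y\leftarrow f(\text{buffer})$. The buffer stores only readings that $f$ uses.

\begin{lemma}\label{lem:filter}
Let $\tau_1<\dots<\tau_h$ be the first points of an auxiliary Poisson process of rate $R$. From time $O(\log n)$ on,
\[
y(t)=\E_\tau f\bigl(\lambda\x(t-\tau_1),\dots,\lambda\x(t-\tau_h)\bigr)+O(\nu),
\]
where $\x(t)=\x(0)$ for $t<0$.
\end{lemma}
\begin{proof}
Let $B_j$ be the population mean of $(1,\xi_1)\otimes\dots\otimes(1,\xi_j)$, where $\xi_1,\dots,\xi_j$ are the newest $j$ observations, and let $B_0=1$. Then
$\dot B_j=R\bigl((1,\lambda\x)\otimes B_{j-1}-B_j\bigr)+O(\nu)$.
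View $f$ as a linear form on tensors. Then $\dot y=R\bigl(f((1,\lambda\x)\otimes B_{h-1})-y\bigr)+O(\nu)$. Solving these linear equations in turn gives the formula, since the initial values are forgotten exponentially fast.
\end{proof}

Let $\phi$ be a continuous function, with values in $[-1,1]$, of the means of some fields whose rates are already fixed. For each $\eta>0$, there is a filter whose mean stays within $\eta$ of $\phi$ from time $O(\log n)$ on. Indeed, take one reading from each observation, and apply a rational approximation of $\phi$ to the empirical averages. Choose $h$ large, then $R$ large, then $\lambda_0$ close to $1$. The claim follows from Lemma~\ref{lem:filter}, the law of large numbers and uniform continuity. We call this filter a \emph{control} for $\phi$. Controls never take other controls as arguments.

\subsection{Amplifiers}

A control has a constant additive error. We also need fields whose errors are \emph{multiplicative}. An \emph{amplifier} with parameters $G,R$ is a field $u$ whose rules include:
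\begin{itemize}
\itemsep0em
\item[(A1)] at rate $R$: if $\own(u)=0$, then $u\leftarrow\obs(u)$;
\item[(A2)] at rate $2G$: if $\own(u)=-\obs(u)$, then give $u$ the value $0$.
\end{itemize}
Its \emph{amplitude} is $\hat u=\sqrt G\,u$.

\begin{lemma}\label{lem:amp}
Let $\eta>0$.
\begin{itemize}
\itemsep0em
\item[(a)] Suppose that during a time interval the other rules overwrite $u$ only with signs, at total rate at most $G$ per agent. For $R$ large and $\lambda_0$ close to $1$, after the first unit of time, (A1) and (A2) contribute $(G(1-u^2)+e)u$ to the drift of $u$, where $|e(t)|\le\eta$.
\item[(b)] Let $a_1,\dots,a_k$ be bounded continuous functions of means of fields other than controls. Let each $v_i$ be the mean of a field or an amplitude, possibly $\hat u$. If $a_i$ is constant, $v_i$ may also be the squared amplitude of an amplifier built earlier. There is an amplifier whose amplitude has, from time $O(\log n)$ on, the drift
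\[
-\hat u^3+e\hat u+\sum_i(a_i+e_i)v_i+O(1/n),\qquad |e(t)|,|e_i(t)|\le\eta .
\]
Its parameters $G,R$ depend on the $a_i$ only through $k$ and their bounds.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $u_0$ be the fraction of agents with value $0$. The two rules contribute
\begin{equation}\label{eq:gain}
\bigl(\lambda Ru_0+\lambda G(1-u_0)-G\bigr)u ,
\end{equation}
and $\dot u_0=G(1-\lambda u^2)-Ru_0+O(Gu_0)+O(\nu)$. For large $R$, we have $u_0=O(G/R)$ after time $1/2$, and from then on $\dot u=O(G)$. After another half unit, $Ru_0=G(1-\lambda u^2)+O(G^2/R)$. Substitute this into~\eqref{eq:gain}.

(b) A rule $u\leftarrow\own(\gamma)\obs(y)$ of rate $r$ contributes $r(\lambda\gamma y-u)$ to the drift. If $v_i=\rho y$, where $\rho$ is a constant, take $\sqrt G\ge\rho$ and $r\ge\sup|a_i|$, and let $\gamma$ be a sufficiently accurate control for $a_i\rho/(r\sqrt G)$. If $v_i=\rho y^2$, use $u\leftarrow\pm\own(y)\obs(y)$ at rate $|a_i|\rho/\sqrt G$. Let $G$ be a large perfect square, so that these rates sum to at most $G-1$. Add the rule $u\leftarrow0$, which writes a fair sign, to bring the total to $G$. The terms $-ru$ now cancel the term $Gu$ from (a). Multiplying by $\sqrt G$ gives the claim. Amplifiers that use each other's amplitudes are given the same $G$.
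\end{proof}

From now on the name of an amplifier stands for its amplitude. The coefficient $a_i$ of its own amplitude is its \emph{gain}.

\begin{lemma}\label{lem:escape}
Let $u$ be a vector of $d$ amplitudes from Lemma~\ref{lem:amp}(b) with common parameters $G,R$. Let $b$ be its drift, and let $a>0$. W.h.p., the inequality
\begin{equation}\label{eq:repel}
u\cdot b\ \ge\ a|u|^2-n^{-0.8}|u|
\end{equation}
never holds throughout an interval of length $C\ln n+1$, where $C$ depends only on $a,D,G,R$. If $d$ is large in terms of these constants, we can take $C=4/a$.
\end{lemma}
\begin{proof}
The coordinates jump separately, each with variance rate between $c_1/n$ and $c_2/n$, where $c_1,c_2$ depend only on $G,R$. The lower bound comes from the rule $u\leftarrow0$. Put
\[
\alpha=2D,\qquad K=2(\alpha+1)c_2/a,\qquad Q=|u|^2+K/n,\qquad V=Q^{-\alpha}.
\]
Under~\eqref{eq:repel}, Taylor's formula bounds the drift of $V$, divided by $V$, by
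\[
-\alpha\,\frac{2a|u|^2+c_1d/n}{Q}+2\alpha(\alpha+1)\frac{c_2|u|^2}{nQ^2}+O(n^{-0.3})
\ \le\ -\alpha\min(a,c_1d/K)+o(1).
\]
Here the third-order remainder is $O(n^{-2}Q^{-3/2})=O(n^{-1/2})$. Let $\varrho=\frac12\min(a,c_1d/K)$. Then $e^{\alpha\varrho t}V$ is a supermartingale until~\eqref{eq:repel} fails. Since $\Omega(1)\le V\le O(n^\alpha)$, the inequality persists for time $(2/\varrho)\ln n$ with probability $O(n^{-2D})$, from any configuration. Take a union bound over integer starting times.
\end{proof}

\section{Overview of Protocol Designs}\label{designs}

Throughout, $\eps>0$, $\delta_0<1/2$ and $D$ are arbitrary constants. All protocols are universal, have a constant number of states, and start from an arbitrary configuration.

\subsection{Main Routine: A Clock Driven by Fluctuations}

Two amplifiers form a \emph{hand} which moves around a circle divided into $m$ \emph{hours}. In the middle of each hour the hand waits until one of that hour's \emph{timers} becomes large. A timer is an amplifier that grows during its own hour and decays during the others. It starts from the level of the fluctuations, so the wait takes time $\Theta(\log n)$.

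\begin{theorem}\label{thm:clock}
For every $m\ge3$ there is a protocol with the following property, w.h.p. After $O(\log n)$ rounds, and up to round $n^D$, time consists of intervals of $\Theta(\log n)$ rounds separated by gaps of $O(1)$ rounds. In each interval all but $\eps n$ agents display the same hour, and this hour advances by one modulo $m$ from each interval to the next.
\end{theorem}

In the model of~\cite{DK} there is no noise, and each of $\#X$ sources remains in a fixed state $X$.

\begin{corollary}\label{cor:dk}
In that model there is a protocol with the following properties.
\begin{enumerate}
\itemsep0em
\item If $1\le\#X\le n/2$, then in any window of $\sqrt n$ rounds after the first $O(\log n)$, the non-sources form a clock as in Theorem~\ref{thm:clock}, with probability $1-O(n^{-1/2})$.
\item If $\#X=0$, then with probability $1-O(1/n)$, after $O(\log^2n)$ rounds all agents display ``off'' forever, and the hand and timers have amplitude $o(1)$ up to round $n^D$.
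\end{enumerate}
\end{corollary}

Thus the period can remain $\Theta(\log n)$ when $\#X=\Theta(n)$. Without a source the oscillation stops, although individual agents still change state.

\subsection{A Machine Stored in the Frequencies}

With the clock we operate a finite control and a constant number of \emph{registers}. A register stores a real number as the ratio of two means, so that the unknown $\lambda$ cancels. The digits of these numbers form a tape. The machine also has \emph{sensors}, which supply random signs (Section~\ref{sensors}).

A \emph{program} is a deterministic algorithm with a parameter $\ell$ and a memory word of $O(\ell)$ bits. In one \emph{iteration} it receives a sign from each sensor and an $\ell$-digit estimate of each $n_\sigma/n$. It updates the memory word and may \emph{announce} a bit. An iteration must take space $O(\ell)$ and time polynomial in $\ell$, on every memory word.

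\begin{theorem}\label{thm:sim}
There is an absolute constant $C_1$ such that every program has a protocol with the following properties, w.h.p., up to round $n^D$.
\begin{enumerate}
\itemsep0em
\item After $\polylog n$ rounds the population executes the program, from some memory word and with some $\ell\in[\log_2n,\,C_1\log_2n]$. Each iteration takes $\polylog n$ rounds, and the estimates have error at most $n^{-1/3}$.
\item The execution is interrupted at most $O(\log n)$ times. Each time it restarts from the all-zero word, possibly with a new $\ell$ in the same range.
\item All but $\eps n$ agents output the last announced bit, except for $O(\log n)$ rounds after it changes.
\end{enumerate}
\end{theorem}

A program may ignore its memory. Hence any question that can be answered in polynomial time and linear space from $n^{-1/3}$-approximations of the input frequencies is solvable in $\polylog n$ rounds.

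\subsection{Protocol for \textsc{Broadcast}}

A sensor amplifies its own fluctuation until its sign is visible. If the inputs are fed into it, the sign acquires a bias of order at least $\min(1,|\Delta|/\sqrt n)$. A program then finds the direction of this bias without knowing its size.

\begin{theorem}\label{thm:br}
\textsc{Broadcast} is solvable with $\eps$-error in $(1+n/\Delta^2)\polylog n$ rounds.
\end{theorem}

\subsection{Protocol for \textsc{Decide}}

If a signal is attenuated by a large power of $n$, a sensor responds to it almost exactly linearly. Ratios of responses then reveal ratios of signals. One such ratio is $1/(n-1)$, the probability that an agent meets the same partner in two given interactions. In this way the machine learns $n$ and all $n_\sigma$.

\begin{theorem}[Main theorem]\label{thm:bpl}
For a symmetric predicate $\Pi$, the following are equivalent.
\begin{enumerate}
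\itemsep0em
\item $\Pi\in\BPL$.
\item For all $\eps>0$ and $\delta_0<1/2$, \textsc{Decide}$(\Pi)$ is solvable with $\eps$-error in $n^{O(1)}$ rounds.
\item For some $\eps<1/2$, \textsc{Decide}$(\Pi)$ is solvable without noise with $\eps$-error in $n^{O(1)}$ rounds.
\end{enumerate}
\end{theorem}

\section{Analysis of the Clock}

The hand is a pair of amplifiers $z=(z_1,z_2)$. Let $\theta=\frac m{2\pi}\arg z\in\mathbb R/m\mathbb Z$. Hour $j$ is the arc $[j,j+1]$, and its \emph{core} is $[j+0.3,j+0.7]$. We use the same words for the periods that the hand spends there.

Hour $j$ has $d$ timers, and $U_j$ is the largest of their absolute amplitudes. Each has drift
\[
(a_j-u^2+e)u,\qquad |e|\le0.1 .
\]
The gain $a_j\in[-2,1]$ is $1$ on core $j$ and $-2$ outside hour $j$. We take $d$ large enough for the last claim of Lemma~\ref{lem:escape} with $a=1/2$.

For $|z|\le2$, the hand has drift
\[
(1-|z|)z+\tfrac{2\pi}m\,\omega\,z^\perp+Ez,\qquad \|E\|\le 0.1/m,
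\]
where $z^\perp=(-z_2,z_1)$. To obtain this from Lemma~\ref{lem:amp}, give $z_i$ the gain $\max(1-|z|,-1)+\min(z_i^2,4)$. For $|z|\ge2$ the radial speed is then at most $-|z|/2$. The speed $\omega\in[-1,1]$ satisfies:
\begin{itemize}
\itemsep0em
\item $\omega=1$, unless $\theta\in[j+0.4,j+0.6]$ and $U_j<1/2$ for some $j$;
\item $\omega=-1$ if $\theta\in[j+0.45,j+0.55]$ and $U_j\le1/4$.
\end{itemize}
These conditions on $a_j$ and $\omega$ are imposed for $|z|\ge1/2$. We choose any continuous functions satisfying them.

\begin{proof}[Proof of Theorem~\ref{thm:clock}]
While $|z|\le0.8$, inequality~\eqref{eq:repel} holds with $a=0.1$. So after time $O(\log n)$ we have $|z|\in[3/4,5/4]$, and the radial drift keeps it there. From then on $|\dot\theta-\omega|\le0.1$. The hand therefore goes from one core to the next in time $O(1)$, and never leaves a core backwards.

\emph{A core lasts at most $9\ln n$.} In core $j$, while $U_j\le0.6$, the timers of hour $j$ satisfy~\eqref{eq:repel} with $a=1/2$. So one of them reaches absolute value $0.6$ within time $8\ln n+1$, unless the hand has already left. It then stays above $1/2$, and the hand leaves in time $O(1)$.

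\emph{Eventually a core lasts at least $\frac13\ln n$.} Let $h_j=\ln\max(U_j,n^{-0.4})$. As $\nu=o(n^{-0.4})$, the value $h_j$ grows at rate at most $1.11$. Outside hour $j$ it falls at rate at least $1.89$ until it reaches its minimum, where it stays.

Call $j$ \emph{ready} if $h_j$ is minimal and the hand is outside hour $j$. While no hour is ready, $\sum_jh_j$ falls at rate at least $2$. Hence some $j$ is ready within time $O(\log n)$. When the hand next enters hour $j$, the value $U_j$ needs time $0.36\ln n-O(1)$ to reach $1/4$. Until then the hand cannot pass $j+0.5$. So this core lasts at least $\frac13\ln n$. Since $1.89/3>0.4$, all other hours are ready when it ends. By induction the bound holds for all later cores.

For the display, take for each $j$ a control for a function which is $1$ on hour $j$ and $-1$ on the other cores. An agent displays the least $j$ for which its own value of this control is $1$, or $0$ if there is none. Accuracy $\eps/m$ suffices.
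\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dk}]
We use \cite[Theorem 3]{DK}. For each $\eps'>0$ it gives a universal constant-state protocol with two properties, from any configuration. If $\#X\ge1$, then at any given step after $O(\log n)$ rounds, at least $(1-\eps')n$ agents say yes, with probability $1-O(1/n)$. If $\#X=0$, then with probability $1-O(1/n)$ all agents say no forever after $O(\log^2n)$ rounds.\footnote{The proof in~\cite{DK} is written out for $\#X\le cn$. For larger $\#X$, it suffices to let an agent also say yes if one of its last $h$ partners was a source, with $h$ a large constant.}

Run that protocol, and let the non-sources run the clock among themselves by separate rules. Ignoring the sources slows the clock by a bounded factor. An agent that says no displays ``off''. Let the gains of the hand and the timers depend continuously on the fraction of non-sources saying yes. They are as above if it is at least $3/4$, and equal $-1$ if it is $0$.

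If $\#X=0$, all amplitudes decay to $O(\nu)$. If $\#X\ge1$, take a union bound over steps $\eps'n$ apart. With probability $1-O(n^{-1/2})$, the fraction is $1-O(\eps')$ throughout the window and for $O(\log n)$ rounds before it. The preceding proof then applies.
\end{proof}

\section{Analysis of the Machine}

We now prove Theorem~\ref{thm:sim}. Take the clock with $m=8$ and divide its rates by $3L$. Each core then lasts between $L\ln n$ and $27L\ln n$. A revolution of the hand is a \emph{tick}. We consider only times after the clock has settled and completed a tick.

Call a wait \emph{short} if it is at most $C\ln n+O(1)$, with $C$ depending only on $D$. The gates, latches, registers and sensors below have rates independent of $L$ and of the program, and their analysis involves finitely many short waits. We fix $L$ so that each is less than a tenth of a core. Other constants may depend on $L$ and on the program. The accuracies of the machine's controls are chosen after everything else except $\lambda_0$.

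\subsection{Gates and Latches}

A \emph{test} is a pair of disjoint closed sets of values of the means. It \emph{holds} on the first set and \emph{fails} on the second.

A \emph{gate} of hour $j$ is an amplifier $g$ with drift $(a-g^2+e)g$, where $|e|\le0.02$, together with a test. The continuous gain $a\in[-1,1]$ is $1$ if the hand is in core $j$ and the test holds. It is $-1$ if the hand is outside hour $j$ or the test fails. The gate is \emph{closed} if $g=O(\nu)$, and \emph{open} if $|g|\ge0.9$.

A \emph{latch} of hour $j$ is an amplifier $b$ with drift
\[
(1-b^2+e)b+(2+e_+)g_+^2-(2+e_-)g_-^2,\qquad |e|,|e_\pm|\le0.02 .
\]
Here $g_+$ is a gate of hour $j$ for some test, and $g_-$ is a gate for the opposite test.

\begin{lemma}\label{lem:latch}
W.h.p.\ the following hold in every tick.
\begin{itemize}
\itemsep0em
\item[(a)] A gate of hour $j$ closes shortly after core $j+1$ begins, and stays closed until hour $j$ returns. If its test fails throughout hour $j$, it remains closed. If its test holds throughout hour $j$, it opens shortly after core $j$ begins and stays open to the end of that core. It then keeps its sign, up to $O(\nu)$, until hour $j$ returns.
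\item[(b)] A latch of hour $j$ has $|b|\ge0.9$ from the start of hour $j+2$ until hour $j$ returns. Its sign is $+$ if its test held throughout hour $j$, and $-$ if it failed throughout. If this rewrites the sign it already had, then $|b|\ge0.9$ without interruption.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Gain $-1$ causes exponential decay to $O(\nu)$. With gain $1$, inequality~\eqref{eq:repel} holds with $a=0.05$ while $|g|\le0.95$. So $|g|$ reaches $0.95$ after a short wait, and then stays above $0.9$. Between the end of the core and the end of the hour it changes by a bounded factor, and afterwards it decays.

(b) When both gates are closed, they contribute $O(\nu^2)=o(n^{-0.8})$ to the drift. So the same argument shows that $|b|$ reaches $0.95$ and then stays above $0.9$. If $g_+$ is open and $g_-$ is closed, the drift is at least $1$ for $b\le0.95$. As long as $g_-$ is closed, $b$ cannot fall back through $0.9$. The opposite case is symmetric.
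\end{proof}

A latch therefore takes a definite sign even when its test is inconclusive.

\subsection{Registers}

A register is a pair of filters $Z=(p,q)$ of rate $1$. Its \emph{value} is the slope $q/p$. For $A,B,C\in\mathbb R^2$ define
\[
F(A,B,C)=\tfrac13\Bigl[\bigl(\tfrac76-\tfrac14B\cdot C\bigr)A+\bigl(\tfrac76-\tfrac14A\cdot C\bigr)B+\bigl(\tfrac76-\tfrac14A\cdot B\bigr)C\Bigr].
\]
On $[-1,1]^2$ this is a combination of $A,B,C$ with \emph{positive} coefficients. Its first coordinate is
\[
F_1=\tfrac7{18}(A_1+B_1+C_1)-\tfrac14A_1B_1C_1-\tfrac1{12}(A_1B_2C_2+A_2B_1C_2+A_2B_2C_1).
\]
For sign vectors, $|F_1|\in\{2/3,1\}$ if $A_1=B_1=C_1$, and $|F_1|\le8/9$ otherwise. The same holds for $F_2$. Moreover, if $A,B,C$ have slopes in $[-\frac12,\frac12]$ and first coordinates in $[x,1]$, where $0\le x\le\frac12$, then
\begin{equation}\label{eq:restore}
F_1\ \ge\ \tfrac7{18}(A_1+B_1+C_1)-\tfrac5{16}A_1B_1C_1\ \ge\ \tfrac76x-\tfrac5{16}x^3\ \ge\ 1.08\,x .
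\end{equation}
The second inequality holds because the expression before it increases in each variable on $[0,1]$.

A register of hour $j$ has finitely many \emph{instructions}. Instruction $i$ consists of a gate $g_i$ of hour $j$ and a linear map $w_i$ from observations to $[-1,1]^2$. We use two kinds, each scaled by a positive constant:
\begin{itemize}
\itemsep0em
\item \emph{affine:} $w=(\obs(p'),\ \alpha\obs(q')+\beta\obs(p'))$, for another register $(p',q')$;
\item \emph{load:} $w=(\obs(\one),\ \beta\obs(y))$, for a field $y$.
\end{itemize}
The slope of $w(\lambda\x)$ is $\alpha q'/p'+\beta$ or $\beta y$, respectively. It does not depend on $\lambda$.

Let $\gamma$ be a control for a function that is $-1$ on core $j$ and $1$ outside hour $j$. The two filters use the two coordinates of
\[
f=\frac{1+\gamma^{(4)}}2\,F\bigl(Z^{(1)},Z^{(2)},Z^{(3)}\bigr)+\frac{1-\gamma^{(4)}}2\,\operatorname*{avg}_i\ g_i^{(5)}g_i^{(6)}w_i^{(7)},
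\]
where a superscript tells which of seven observations is read. Put $\zeta=n^{-0.4}$.

\begin{lemma}\label{lem:reg}
Suppose that throughout hour $j$ the test of one instruction holds and those of the others fail. Suppose that throughout hours $j$ and $j+1$ its vector $w(\lambda\x)$ has first coordinate $\Omega(1)$ and slope in an interval $J\subseteq[-0.4,0.4]$. Then, from the start of hour $j+2$ until hour $j$ returns, $p\ge1/2$ and $q/p$ is within $\zeta$ of $J$. Nothing is assumed about the earlier content of the register.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:filter} and the form of $F$ give
\begin{equation}\label{eq:renew}
Z(t)=\int_0^\infty k(t,r)Z(t-r)\,dr+I(t)+O(\nu),\qquad 0\le k(t,r)\le Ce^{-r/2},
\end{equation}
where $k$ is a scalar and $I$ comes from the instructions. Delays longer than a short wait contribute $O(\nu)$.

Write $J=[v_1,v_2]$, and let $\psi$ be either of the linear forms $q-v_1p$ and $v_2p-q$. By Lemma~\ref{lem:latch}(a), from shortly after the start of core $j$ until hour $j$ returns,
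\[
I_1\ge-O(\nu),\qquad \psi(I)\ge-O(\nu).
\]
Moreover, $I_1\ge c$ during the rest of the core and for any constant time after it. Indeed, with constant probability all the delayed times then lie in the part of the core where the gate is open.

\emph{Erasing.} Once core $j$ has lasted time $O(1)$, we have $\int k(t,r)e^{r/4}dr\le1/2$, because $\lambda\gamma$ is close to $-1$. By~\eqref{eq:renew}, the negative parts of $p$ and $\psi(Z)$ then decay at rate $1/4$ down to $O(\nu)$. Applying~\eqref{eq:renew} again, we get $p\ge c$ and $\psi(Z)\ge-O(\nu)$ throughout the second half of the core.

We continue from there, for as long as $p$ exceeds a sufficiently small constant and $|q|\le p/2$. The next two steps give strictly better bounds. Since jumps have size $O(1/n)$, neither condition can be the first to fail.

\emph{Size.} By~\eqref{eq:renew}, $p\ge I_1-O(\nu)\ge c$ until a constant time after hour $j$ ends. Outside hour $j$, the value $\lambda\gamma$ is close to $1$. Choose an absolute constant $r_1$ with $\Pr[\tau_7>r_1]\le0.001$. From time $r_1$ after the end of hour $j$, inequality~\eqref{eq:restore} gives
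\[
p(t)\ge1.05\,\min\Bigl(\tfrac12,\ \inf_{[t-r_1,t]}p\Bigr).
\]
So $p$ stays bounded below, reaches $1/2$ in time $O(1)$, and stays at least $1/2$.

\emph{Slope.} Let $H(t)$ be the supremum of $\max(0,-\psi(Z)/p)$ from the middle of core $j$ to time $t$. It is $O(\nu)$ at the end of that core. Choose a constant $r_0>0$ so small that $\int_0^{r_0}k(t,r)\,dr\le p(t)/2$. We also have $\int k(t,r)p(t-r)\,dr\le p(t)+O(\nu)$. Applying $\psi$ to~\eqref{eq:renew} and splitting the integral at $r_0$ gives
\[
-\psi(Z(t))/p(t)\le\tfrac12H(t)+\tfrac12H(t-r_0)+O(\nu).
\]
Hence $H(t)\le H(t-r_0)+O(\nu)$. A tick lasts $O(\log n)$, so $H=O(\nu\log n)=o(\zeta)$.
\end{proof}

\subsection{One Tick}

The state of the finite control is stored in a bank of latches. Each register has an auxiliary copy. A tick proceeds as follows.
\begin{itemize}
\itemsep0em
\item \emph{Hours 0, 1.} A second bank of latches records the control state and the results of tests on registers and sensors, and of the alarm test below.
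\item \emph{Hours 2, 3.} According to the second bank, the new control state is written, and each auxiliary register executes one instruction. Instructions read main registers or read-only fields.
\item \emph{Hours 4, 5.} Each auxiliary register is copied to its main register.
\item \emph{Hours 6, 7.} The sensors and the alarm amplifier operate.
\end{itemize}
Each latch and register is read only while Lemma~\ref{lem:latch} or~\ref{lem:reg} keeps it fixed. So the control runs as an exact finite automaton, from an arbitrary state. In each tick it can load a register, or apply to a previously loaded register one of finitely many affine maps. The additive error is at most $2\zeta$, provided the results lie in $[-0.39,0.39]$. If this proviso fails, the register's content is arbitrary until the next load, but tests on it still have definite results.

For each register we test $q/p\ge0.1$ against $q/p\le0.09$, and likewise for $-q/p$, within the set $p\ge1/2$. One latch holds the last announcement. Each agent outputs its own value of a control for the sign of this latch. This gives claim 3 of Theorem~\ref{thm:sim}.

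\subsection{Counting to $\log n$}

The machine needs to know how many digits it can trust. We use one register $W=(p_W,q_W)$ and an amplifier $\chi$ with drift
\[
(a-\chi^2+e)\chi+(1+e')q_W,\qquad \kappa=\tfrac1{1000L},\quad|e|\le\kappa/2,\quad|e'|\le1/2 .
\]
The gain $a\in[-1,\kappa]$ is $-1$ on core $6$ and $\kappa$ outside hour $6$. In hour $0$ a latch tests $\chi\le\sqrt\kappa/6$ against $\chi\ge\sqrt\kappa/3$. If it takes the sign $+$, the \emph{alarm rings} and $W$ is loaded with $1/3$. Otherwise $W$ is loaded with $q_W/3$. This is done in every control state.

\begin{lemma}\label{lem:alarm}
The alarm rings within $O(\log n)$ ticks. Consecutive alarms are between $10^{-4}\ln n$ and $0.1\ln n$ ticks apart.
\end{lemma}
\begin{proof}
Suppose $|q_W|\le n^{-0.1}$ during hours $6,7,0$. Then $\chi=O(n^{-0.1})$ at the end of core $6$. By the end of hour $0$ this bound grows by a factor $O(e^{1.5\kappa\cdot54L\ln n})=O(n^{0.081})$. So the alarm rings.

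Suppose instead that $q_W\ge n^{-1/5000}$ during these hours. Then $\chi\ge cn^{-1/5000}$ at the start of core $7$. It grows at exponential rate at least $\kappa/4$ while $\chi\le\sqrt\kappa/2$. Since $e^{\kappa L\ln n/4}=n^{1/4000}$, it reaches $\sqrt\kappa/2$ in this core, and the alarm does not ring.

Both loads satisfy the hypotheses of Lemma~\ref{lem:reg}, whatever the content of $W$. So after one tick, $p_W\in[1/2,1]$ whenever $W$ is read. Each tick without an alarm then multiplies the value of $W$ by a factor in $[1/6,1/3]$, up to an error $2\zeta$. The lemma follows, since $5000\ln6<10^4$ and $\ln3>1$.
\end{proof}

\subsection{The Tape}

\paragraph{Stacks.} A register encodes a stack of signs. The empty stack is $0$. Pushing $b$ maps $v$ to $v/3+2b/9$, and popping $b$ is the inverse map. All values lie in $[-1/3,1/3]$, and a stack with top $b$ has $bv\ge1/9$. Our two tests therefore read the top, or detect emptiness, as long as the error is $o(1)$.

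\paragraph{Passes.} A \emph{pass} is the period between two alarms. The tape has a constant number of tracks, and there are two sets of stacks, each with one stack per track. At an alarm, whatever its state, the control exchanges the roles of the sets and loads $0$ into the receiving set. It then moves the tape across, one cell per tick, rewriting cells on the way.

Each stack is thus cleared, pushed during one pass, and popped during the next. Its error never exceeds $3^{0.1\ln n}\cdot O(\zeta\log n)=o(1)$. From the second full pass on, all stacks are read correctly. Passes sweep the tape in alternating directions, so $O(1)$ passes simulate a step of a Turing machine confined to the tape.

\paragraph{Length.} Each set has one more stack, which receives a mark every $2000$ ticks. In the next pass one mark is popped per cell. If the tape ends before the marks do, the control extends it with blank cells. If the alarm rings before the tape ends, the remaining cells are lost.

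By Lemma~\ref{lem:alarm}, after the second full pass the length $\ell_0$ lies in $[10^{-8}\ln n,\,0.1\ln n]$. An extension never takes it above $\frac12 10^{-4}\ln n+1$, and a loss never takes it below $10^{-4}\ln n-O(1)$. So $\ell_0$ is monotone and changes $O(\log n)$ times. The control notices each change, erases the tape and restarts the program.

Put $\ell=2\cdot10^8\ell_0$. Then $\log_2n\le\ell\le C_1\log_2n$ with $C_1=2\cdot10^7$, which depends neither on $D$ nor on the program. Enough tracks provide any required space $O(\ell)$.

\paragraph{Iterations.} A constant number of tracks hold nested unary counters. They count down regardless of the rest of the tape, and expire after polynomially many passes from any initial content. Their expiry ends the iteration. The control then refills them, clears the work space, and starts the next iteration from the memory word. With enough counters, every properly started iteration finishes in time. The sensors are read in a fixed tick of each iteration, known to the control one tick in advance.

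To estimate $n_\sigma/n$, load $v=n_\sigma/(3n)$ into a spare register. Then repeat the following $\ell$ times: obtain a digit $d\in\{-1,0,1\}$ from the two tests, record it, and apply $v\mapsto2v-d/2$. For the first $0.35\log_2n$ digits the accumulated error is at most $n^{0.35}\zeta\polylog n=o(1)$. During this time $d=0$ implies $|v|\le0.1+o(1)$, and $d=\pm1$ implies $dv\ge0.09-o(1)$. So $|v|\le0.35$ is preserved. Whatever the later digits are, $\sum_id_i2^{-i-1}=n_\sigma/(3n)+O(n^{-0.35})$. This completes the proof of Theorem~\ref{thm:sim}.\qed

\section{Analysis of the Sensors}\label{sensors}

One agent shifts a mean by $1/n$, far less than a register can resolve. Sensors convert such a shift into the bias of a random sign.

A sensor is a field $s$ with rules (A1) and (A2), where $G=1$ and $R$ is a large absolute constant, and two more rules:
\begin{itemize}
\itemsep0em
\item[(S1)] at rate $1/10$: overwrite $s$ with a sign, called a \emph{coin}, whose law depends on the type of sensor;
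\item[(S2)] at rate $2R+6$: if $\obs(\gamma_0)=1$, then $s\leftarrow0$.
\end{itemize}
The control $\gamma_0$, shared by all sensors, follows a function of the hand that is $1$ on core $6$ and $-1$ outside hour $6$. In hour $0$ a latch tests $s\ge1/2$ against $s\le-1/2$. Its sign is the sensor's \emph{result}.

There are three types. In the \emph{fair} sensor the coin is a fair sign. In the \emph{direct} sensor, used for \textsc{Broadcast}, it is a reading of the initiator's input.

The third type is a \emph{probe}. It has eleven \emph{hidden fields} $y_0,\dots,y_{10}$, each of which every agent resamples as a fair sign at rate $1$. Each agent also has eleven pairs of private signs, called \emph{slots}. Each slot is refreshed by its own rule of rate $1$. For $j\ge1$, both slots of pair $j$ are refreshed with $\obs(y_j)$. Pair $0$ is refreshed by the assignments in the table below, whose last column is explained later. The coin is the product of all $22$ slots. When it is used, all the slots are replaced by fair signs.

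\begin{center}\small
\begin{tabular}{llll}
\toprule
Probe $\pi$ & First slot & Second slot & $\phi(\pi)/\lambda^2$\\
\midrule
$1$ & $\obs(\one)$ & $\obs(\one)$ & $1$\\
$2$ & $\own(y_0)\obs(\one)$ & $\own(y_0)\obs(\one)$ & $e^{-d_0}$\\
$3$ & $\obs(y_0)$ & $\obs(y_0)$ & $e^{-d_0}/(n-1)$\\
$4\sigma$ & $\own(\one_\sigma)\obs(\one)$ & $\obs(\one)$ & $\own(\one_\sigma)$\\
$5\sigma$ & $\obs(\one_\sigma)$ & $\obs(\one)$ & $(n_\sigma-\own(\one_\sigma))/(n-1)$\\
\bottomrule
\end{tabular}
\end{center}

\subsection{Independent Trials}

The clock and $\gamma_0$ are not influenced by the rest of the protocol. In this section we condition on their entire history, and assume it has the properties already proved. The machine does not influence the sensors either.

A \emph{trial} consists of hours $6,7,0$. Let $t_0$ be the start of its hour $7$. For each trial define an \emph{ideal copy} of the sensor. It starts with $s=0$ in every agent and with independent fair hidden fields and slots. It then uses the same random choices as the real sensor. Let $S$ be the sign of its mean at the start of hour $0$, with ties broken by a fair sign. Then $S$ is independent of everything that precedes the trial.

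By~\eqref{eq:gain}, with fair coins the drift of $s$ is always $a(t)s+O(1/n)$ with $a$ bounded. On core $6$, rule (S2) overwrites each agent at rate at least $R+3$, so $a\le-1$. From time $t_0+1$ on, Lemma~\ref{lem:amp}(a) gives $a=0.9-s^2+e$ with $|e|\le0.03$. In particular, $a\ge1/2$ for $|s|\le0.6$.

\begin{lemma}\label{lem:ideal}
With probability $1-O(n^{-2D})$, the real sensor and its ideal copy coincide from the end of core $6$ on. If the coins after $t_0$ are independent and fair, then with probability $1-O(n^{-2D})$ the ideal copy has $Ss\ge1/2$ throughout hour $0$.
\end{lemma}
\begin{proof}
After a short wait every hidden value has been resampled. After another, every agent has fired (S1). From then on the two copies use the same coins. An agent on which they disagree causes new disagreements at rate at most $R+2$, and is overwritten at rate at least $R+3$. So the expected number of disagreements decays at rate at least $1$, and after a third short wait there are none. The second claim follows from the proof of Lemma~\ref{lem:escape}, with (S1) supplying the variance.
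\end{proof}

\subsection{Response to a Small Bias}

Generate each reading by comparing $\lambda$ times the initiator's value with a uniform variable on $[-1,1]$. The \emph{schedule} of a trial consists of the following: the firing times of (A1), (A2), (S1), (S2) and the slot rules; all random choices in (A1), (A2), (S2); and the tie-breaking sign. All four rules preserve the order $-1<0<1$. So, given the schedule, $S$ is an increasing function $\Phi$ of the coins. With fair coins, $\E S=0$ by symmetry.

Fix a set $A$ of at least $n/3$ agents. Call an agent of $A$ \emph{isolated} if, during $[t_0-1,t_0]$:
\begin{itemize}
\itemsep0em
\item it fires (S1) exactly once, after refreshing each of its slots, if it has any;
\item it fires none of (A1), (A2), (S2), and is not the initiator for (A1) or (A2).
\end{itemize}
Let $\mathcal J$ be the set of coins used by isolated agents in this interval. It is determined by the schedule.

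\begin{lemma}\label{lem:resp}
Let the coins be independent, with mean $b\in[0,n^{-1/2}]$ on $\mathcal J$ and mean $0$ elsewhere. Then $\E S\ge c\,b\sqrt n$.
\end{lemma}
\begin{proof}
Each agent of $A$ is isolated with constant probability, and these events have covariances $O(1/n)$. So $|\mathcal J|\ge cn$ with probability $1-o(1)$.

Let $\mathcal G$ consist of the schedule and the coins outside $\mathcal J$, up to time $t_0$. No coin of $\mathcal J$ is overwritten, or influences another agent, before $t_0$. Hence $ns(t_0)=B+X$, where $B$ is determined by $\mathcal G$ and $X$ is the sum of the coins in $\mathcal J$.

With fair coins, $\frac d{dt}\E s^2=2\E[as^2]+O(1/n)$. We have $a\le-1$ for all but $O(1)$ time of hour $6$, so $\E s(t_0)^2=O(1/n)$. Thus $\E B^2=O(n)$. With probability at least $1/2$, therefore, $|B|\le C\sqrt n$ and $|\mathcal J|\ge cn$. Call such $\mathcal G$ good.

We claim that if $s(t_0)\ge K'/\sqrt n$, for a large constant $K'$, then $S=1$ with probability at least $3/4$. Since $a$ is bounded, Doob's inequality gives $s(t_0+1)\ge cK'/\sqrt n$ with probability $0.9$. After that, the function $V=(s^2+K/n)^{-\alpha}$ from Lemma~\ref{lem:escape} is a supermartingale while $|s|\le0.6$. By optional stopping, $s$ comes within $2/n$ of zero before reaching $0.6$ with probability at most $(K/(K+c^2K'^2))^\alpha+o(1)\le0.1$. Once at $0.6$, it stays above $1/2$. This proves the claim, and the negative case is symmetric.

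Let $\Gamma(x)=\E[S\mid\mathcal G,X=x]$. It does not depend on $b$, and it is nondecreasing because $\Phi$ is increasing. For good $\mathcal G$, it rises from at most $-1/2$ to at least $1/2$ over an interval $|x|\le C'\sqrt n$. For $x$ in this interval, the local limit theorem for the binomial law gives $\frac d{db}\Pr[X\ge x]\ge c\sqrt n$ on $[0,n^{-1/2}]$. For all $x$ and all $\mathcal G$ this derivative is nonnegative. Summation by parts shows that the bias raises $\E S$ by at least $cb\sqrt n$.
\end{proof}

The control decides whether to use a trial before the trial starts. Number the used trials $1,2,\dots$, and let $\mathcal F_k$ be the history before the $k$-th of them, including auxiliary randomness and the history of the clock. By Lemma~\ref{lem:ideal}, the results of the fair sensor coincide w.h.p.\ with independent fair signs.

\begin{lemma}\label{lem:direct}
Let $\Delta\ge1$. W.h.p., the results of the direct sensor coincide with an adapted sequence of signs $Y_k$ satisfying
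$\E[Y_k\mid\mathcal F_k]\ge\beta:=c\min(1,\Delta/\sqrt n)$.
\end{lemma}
\begin{proof}
Given the schedule, the coins are independent. An agent with input $\sigma$ has coins of mean $\lambda(\Delta-\sigma)/(n-1)\ge0$. This is at least $\Delta/(4n)$ for all agents if $\Delta\ge2$, and for those with $\sigma\le0$ if $\Delta=1$. Let $A$ be this set of agents, and let $b=\min(\Delta/(4n),n^{-1/2})$.

Couple the coins so that they dominate those of Lemma~\ref{lem:resp}, and let $S'_k$ be the sign produced by the latter. By monotonicity and Lemma~\ref{lem:ideal}, w.h.p.\ the result is $+1$ whenever $S'_k=1$. Let $Y_k$ be the maximum of the result and $S_k'$.
\end{proof}

\subsection{Exact Measurements}

\begin{lemma}\label{lem:probe}
W.h.p., the results of each probe $\pi$ coincide with its ideal signs $S_k(\pi)$. These satisfy $\E[S_k(\pi)\mid\mathcal F_k]=\mu_k(\pi)+O(n^{-15})$, where
\[
\mu_k(2)=(n-1)\mu_k(3),\qquad \mu_k(4\sigma)+(n-1)\mu_k(5\sigma)=n_\sigma\,\mu_k(1),\qquad \mu_k(1)\ge\mu_k(3)\ge n^{-11}.
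\]
\end{lemma}
\begin{proof}
Fix a trial. Condition on its schedule and on the history of the ideal hidden fields. No slot value is used twice, so the coins are independent. Let $b_1,\dots,b_N$ be their means. Call a coin \emph{fresh} if all its slots were refreshed, within the trial, since the agent's previous coin. Other coins have mean $0$.

Except with probability $e^{-n^{\Omega(1)}}$, we have $N\le n^{1.1}$ and all hidden fields have means $O(\nu)$. Then $|b_i|=O(\nu^{20})=O(n^{-9})$. The law of the coins thus has density at most $2$ with respect to fair coins. So the first claim follows from Lemma~\ref{lem:ideal}.

The conditional mean of $S$ is the multilinear extension of $\Phi$ at $(b_1,\dots,b_N)$. Its coefficients $\hat\Phi$ have absolute value at most $1$, so it equals
\[
\hat\Phi(\emptyset)+\sum_i\hat\Phi(i)\,b_i+O\bigl((N\max_i|b_i|)^2\bigr).
\]
The last term is $O(n^{-15.8})$. Also $\E\hat\Phi(\emptyset)=0$, and $\hat\Phi(i)\ge0$ by monotonicity.

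Now average over the hidden fields. For a fresh coin, let $d_j$ be the time between the last refreshes of the two slots of pair $j$. Two readings of $y_j$ come from the same agent with probability $1/(n-1)$, and its value is not resampled in between with probability $e^{-d_j}$. Otherwise the two values are independent and fair. So the product of the readings has mean exactly $\lambda^2e^{-d_j}/(n-1)$. In the same way, the product of pair $0$ has the mean $\phi(\pi)$ given by the table. Different pairs are independent. Hence $\E S=\mu(\pi)+O(n^{-15})$, where
\[
\mu(\pi)=\E\sum_{i\text{ fresh}}\hat\Phi(i)\,\phi_i(\pi)\prod_{j=1}^{10}\frac{\lambda^2e^{-d_{ij}}}{n-1}.
\]

The law of the schedule, and the function $\Phi$ that it determines, are the same for all probes. The two identities hold for the $\phi_i$, coin by coin, so they hold for $\mu$. For the same reason $\mu(1)\ge\mu(3)$.

Finally, differentiating the bound of Lemma~\ref{lem:resp} at $b=0$ gives $\E\sum_{i\in\mathcal J}\hat\Phi(i)\ge c\sqrt n$. The coins of $\mathcal J$ are fresh and have all $d_{ij}\le1$. So $\mu(3)\ge c\sqrt n\cdot n^{-11}\ge n^{-11}$.
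\end{proof}

\section{Analysis of Protocol for \textsc{Broadcast}}

\begin{proof}[Proof of Theorem~\ref{thm:br}]
We apply Theorem~\ref{thm:sim} with $D=2$ to the following program. Let $k=\ell^2$. There are $\lceil\ell/\log_2k\rceil+2$ levels, each with an integer counter in $(-k,k)$. Level $1$ adds each result of the direct sensor to its counter. When a counter reaches $\pm k$, it is reset to $0$ and its level \emph{emits} that sign, which the next level adds to its own counter. Each level also counts its current run of equal emissions. When the run reaches length $k$, its sign is announced and the count is reset. A level needs $O(\log k)$ bits, so the memory is $O(\ell)$. Values out of range are read as $0$.

By symmetry let $\Delta>0$, and take $Y_1,Y_2,\dots$ and $\beta$ from Lemma~\ref{lem:direct}. When level $i$ emits, all lower levels have just emitted the same sign, and all counters up to level $i$ are $0$. By induction on $i$, its next emission occurs when the sum of the subsequent $Y$'s first reaches $\pm k^i$.

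This sum $\Sigma_t$ is a submartingale, and $e^{-2\beta\Sigma_t}$ is a supermartingale, since $\cosh2\beta-\beta\sinh2\beta\le1$. So each emission of level $i$ after the first is negative with conditional probability at most $\min(1/2,e^{-2\beta k^i})$. From any counter values, level $i$ emits by the time the sum has grown by $2k^i$.

Let $i^*$ be the least level with $\beta k^{i^*}\ge k$. It exists because $1/\beta\le2^\ell$, and it satisfies $k^{i^*}\le k^2/\beta$. Since $e^{-\Omega(k)}=n^{-\omega(1)}$, Azuma's inequality and a union bound over starting points show that w.h.p.:
\begin{itemize}
\itemsep0em
\item level $i^*$ emits at least once every $O(k^2/\beta^2)$ iterations, and all its emissions after the first are positive;
\item no lower level makes $k$ consecutive negative emissions after its first emission.
\end{itemize}
At the second emission of level $i^*$, all lower levels emit $+1$, which ends any negative run inherited from the initial memory. From then on the higher levels receive only $+1$, so they emit only $+1$. Hence $-1$ is never announced again, and $+1$ is announced within $O(k^3/\beta^2)$ iterations.

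After a restart from the zero word, first emissions obey the same bounds as later ones. So a restart causes no wrong announcement. The $O(\log n)$ restarts multiply the time to the first correct announcement by $O(\log n)$ at most. Since $1/\beta^2=O(1+n/\Delta^2)$, the theorem follows.
\end{proof}

\section{Proof of the Main Theorem}

\paragraph{From 1 to 2.} Let $\mathcal A$ be a $\BPL$ algorithm for $\Pi$ with running time at most $n^a$, for an integer $a$. Put $a'=a+33$. The program works in cycles of $2^{a'\ell}$ iterations, timed by a binary counter. When the counter overflows, the program announces its answer and clears its memory. A cycle has three parts, followed by idle iterations.
\begin{enumerate}
\itemsep0em
\item For each probe $\pi$, compute the average $M(\pi)$ of $2^{32\ell}$ results.
\item Let $\tilde n$ be the integer nearest to $1+M(2)/M(3)$. Let $\tilde n_\sigma$ be the integer nearest to
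\[
\bigl(M(4\sigma)+(\tilde n-1)M(5\sigma)\bigr)\big/M(1).
\]
\item Run $\mathcal A$ a total of $\ell^2$ times on the sorted word with counts $\tilde n_\sigma$, one step per iteration, with random bits from the fair sensor. The answer is the majority of the outcomes.
\end{enumerate}
The sorted word need not be stored, so for the true counts $O(\ell)$ bits suffice. If a computation is undefined or exceeds this space, the program idles until the counter overflows.

Consider a cycle that starts from the zero word and is not interrupted. Let $\bar\mu(\pi)$ be the average of $\mu_k(\pi)$ over the trials of part 1. There are at least $n^{32}$ of them. By Lemma~\ref{lem:probe} and Azuma's inequality, w.h.p.\ we have $M(\pi)=\bar\mu(\pi)+O(n^{-15})$ in all such cycles. The relations of that lemma are linear, so they hold for $\bar\mu$. Both denominators are at least $n^{-11}/2$. Therefore
\[
\frac{M(2)}{M(3)}=n-1+O(n^{-3}),\qquad
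\frac{M(4\sigma)+(n-1)M(5\sigma)}{M(1)}=n_\sigma+O(n^{-3}).
\]
So $\tilde n=n$ and $\tilde n_\sigma=n_\sigma$ for all $\sigma$. Part 3 errs with probability $e^{-\Omega(\ell^2)}=n^{-\omega(1)}$. Thus, w.h.p., every such cycle announces the value of $\Pi$.

Only the first cycle can start from a nonzero word. Every cycle takes at most $n^{a'C_1}\polylog n$ rounds, and there are $O(\log n)$ interruptions. So a correct announcement is made within $n^{a'C_1+1}$ rounds, and all later ones are correct. The constant $C_1$ does not depend on $D$, so we may choose $D=a'C_1+2$. Theorem~\ref{thm:sim} then gives the required protocol.

\paragraph{From 2 to 3, and from 3 to 1.} The first implication is immediate. For the second, let the protocol take at most $n^a$ rounds. Up to the order of the agents, a configuration is the list of counts of (input, state) pairs, which takes $O(\log n)$ bits. Start with all agents in a fixed state and simulate $n^{a+1}$ steps. Each step can be sampled to total variation error $n^{-a-2}$ with $O(\log n)$ random bits and logarithmic space. Output the majority of the agents' outputs. Since $\eps<1/2$, this is correct with probability $1-O(1/n)$. Finitely many small inputs are handled by a table. Hence $\Pi\in\BPL$.\qed

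\end{document}
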